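\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{{\bf R}}
\newcommand{\Sn}{{\bf S}^n}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\cP}{{\cal P}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cU}{{\cal U}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{The optimal H\"older exponent in Aleksandrov's problem with smooth nonnegative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A.D. Aleksandrov showed that a closed convex hypersurface in $\R^{n+1}$ is determined up to homothety by its integral Gauss curvature, and V. Oliker identified its Gauss map with an optimal transport map on $\Sn$. We determine how regular this map is when the curvature has a smooth density which is allowed to vanish. If $\alpha_n$ is the best H\"older exponent valid for all such densities, then
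\[
1/\alpha_n=\log n+O(1).
\]
The lower bound for $\alpha_n$ comes from a maximum principle for averages with respect to a harmonic measure. The upper bound comes from homogeneous solutions of Monge-Amp\`ere equations with polynomial right hand side. The same law holds for the Minkowski problem.
\end{abstract}

\section{Introduction}\label{intro}

A.D. Aleksandrov characterized the measures on the sphere which are integral Gauss curvatures of closed convex hypersurfaces, and proved that the measure determines the hypersurface up to homothety; see \cite{Al} and the account in \cite{Ol07}. Oliker \cite{Ol07} gave a variational solution of this problem. He also showed that the Gauss map of the solution is the optimal map for a transport problem on the sphere with a logarithmic cost. If the measure has a smooth positive density, the solution is smooth, by results of Pogorelov \cite{Pog1} and Oliker \cite{Ol83}. However, the Gauss curvature of a convex hypersurface may vanish, and so the natural class of smooth data consists of all smooth nonnegative densities.

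This paper has two goals. The first is a H\"older estimate for the Gauss map which holds for this whole class, with an exponent of size $1/\log n$. The second is to show by examples that the reciprocal of this exponent is correct up to an additive constant independent of the dimension.

We recall the setting. Let $F$ be the boundary of a convex body in $\R^{n+1}$, $n\ge2$, containing the origin in its interior, and let $\rho$ be its radial function on the unit sphere $\Sn$. The generalized Gauss map assigns to $x\in\Sn$ the outward unit normals of the supporting hyperplanes to $F$ at $\rho(x)x$. The integral Gauss curvature $\mu(\omega)$ of a Borel set $\omega\subset\Sn$ is the spherical Lebesgue measure $\sigma$ of its image under this map. If $\mu=f\sigma$, then the function $h=1/\rho$ satisfies, in the weak sense,
\begin{equation}\label{MA}
h\,(h^2+|\nabla h|^2)^{-\frac{n+1}2}\det(\nabla^2h+hI)=f\quad\mbox{on }\Sn .
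\end{equation}
The Gauss map is single valued and H\"older continuous with exponent $\alpha$ exactly when $\rho\in C^{1,\alpha}(\Sn)$. Denote by $\alpha_n$ the supremum of those $\alpha\in(0,1]$ for which $\rho\in C^{1,\alpha}$ whenever $f\in C^\infty(\Sn)$.

\begin{theorem}\label{main}
There are absolute constants $C$ and $n_0$ with the following properties.

{\em (i)} Let $n\ge2$. If the integral Gauss curvature of $F$ has a density $f\in C^{2n-2}(\Sn)$, then $\rho\in C^{1,\alpha}(\Sn)$ with $\alpha=1/(\log n+C)$.

{\em (ii)} Let $n\ge n_0$. There is a closed convex hypersurface, smooth except at one point, whose integral Gauss curvature has a density $f\in C^\infty(\Sn)$ and for which $\rho\notin C^{1,\alpha}(\Sn)$ with $\alpha=1/(\log n-C)$.

Consequently, $1/\alpha_n=\log n+O(1)$. Both statements hold also for the Minkowski problem, that is, with the surface area measure in place of the integral Gauss curvature and the support function in place of $\rho$.
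\end{theorem}

Equivalently, the first dimension in which smooth data fail to give $C^{1,\alpha}$ solutions lies, for small $\alpha$, between two constant multiples of $e^{1/\alpha}$. In particular, no positive exponent serves in all dimensions. The obstruction is present already for algebraic data. We construct a convex function $u_0$ on $\R^n$, smooth outside the origin, such that $\det D^2u_0$ is a polynomial and $u_0=c|x_1|^{1+\alpha}$ on the first coordinate axis, where $c>0$ and $1/\alpha=\log n+O(1)$. We do not determine the exact value of $\alpha_n$ in any fixed dimension $n\ge4$.

The degenerate equation (\ref{MA}) was studied by Guan and Li \cite{GL}. They proved $C^{1,1}$ regularity for smooth $f\ge0$ when $n=2,3$, and in higher dimensions under additional conditions on $f^{1/(n-1)}$. For the Dirichlet problem, Guan \cite{Guan} and Guan, Trudinger and Wang \cite{GTW} obtained $C^{1,1}$ solutions when $f^{1/(n-1)}\in C^{1,1}$, and Lyu \cite{Lyu} when $f^{3/(2n-2)}\in C^{2,1}$. Such conditions fail for functions as simple as $x_1^2$ when $n\geq 4$, and it was pointed out in \cite{GTW} that for geometric applications one would like to assume only smoothness of $f$. Examples of Wang \cite{Wang}, see also \cite{DPZ}, show that these powers of $f$ cannot be improved, but in those examples $f$ has only finitely many derivatives. Caffarelli's $C^{1,\alpha}$ theory \cite{Caf} requires a doubling condition, which a smooth nonnegative function need not satisfy.

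The logarithm in Theorem \ref{main} has the following source. On the scales which matter, the restriction of $f$ to a line is indistinguishable from a polynomial of degree comparable to $n$, and the logarithm of such a polynomial is subharmonic in the complex plane. This allows us to compare $h$ with its averages against a harmonic measure on the line. The first absolute moment of that measure grows logarithmically. The examples are built from polynomials for which the comparison is nearly an equality.

Several ingredients have antecedents. Maximum principles involving several points go back to Korevaar \cite{Kor} and Ishii and Lions \cite{IL}. Our use of a Schur complement is a finite difference version of the way the exponent $1/(n-1)$ arises in \cite{GL,Guan}. The anisotropic scaling in the examples is that of Wang \cite{Wang}, and homogeneous solutions of degenerate equations in the plane were studied by Daskalopoulos and Savin \cite{DS}. The passage from a homogeneous singular solution to a solution of a perturbed equation is in the spirit of \cite{CHS}. A logarithmic rate is also familiar from polynomial approximation with the weight $e^{-|t|}$ \cite{FGR}, which is the weight that appears in our construction.

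In section \ref{est} we prove part (i) of Theorem \ref{main}. In section \ref{hom} we reduce the existence of homogeneous solutions to the existence of a polynomial with a certain property, and in section \ref{pol} we construct this polynomial. In section \ref{closed} we pass to closed hypersurfaces and prove part (ii).

\section{A H\"older estimate for the Gauss map}\label{est}

\subsection{Averages with respect to a harmonic measure}

In this section $N=2n-2$ and $R=N^2$. Let $m$ be the harmonic measure of the complement of $[-R,R]$ in the Riemann sphere, evaluated at the point $i$ (see \cite{Ran} for the basic facts). By the Joukowski map it is the even probability measure
\[
dm(t)=\frac{\sqrt{1+R^2}\,dt}{\pi(1+t^2)\sqrt{R^2-t^2}},\qquad |t|<R .
\]
The following is a form of the Bernstein-Walsh inequality.

\begin{lemma}\label{BW}
For every complex $z$ we have $\int\log|t-z|\,dm(t)\ge\log|z-i|-1/R$. If $p$ is a polynomial of degree at most $N$ and $p(0)=1$, then $\int\log|p|\,dm\ge-1/N$.
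\end{lemma}

\begin{proof}
Let $G$ be the Green function of the complement of $[-R,R]$ with pole at infinity. The function $\log|\cdot-z|-G$ is subharmonic and bounded above there, and $G(i)=\operatorname{arsinh}(1/R)\le1/R$. This gives the first inequality. The integral is unchanged if $z$ is replaced by $\bar z$, so it is at least $\log|z|-1/R$. Apply this to each factor $1-t/z$ of $p$.
\end{proof}

Put $Q(s)=\int_{|s|}^R(t-|s|)\,dm(t)$. For $U\in C^2[-R,R]$, Taylor's formula gives
\begin{equation}\label{kernel}
\int(U(t)-U(0))\,dm(t)=\int U''(s)Q(s)\,ds .
\end{equation}
Since $\pi\int_{|s|}^Rt\,dm=\operatorname{artanh}\sqrt{(R^2-s^2)/(1+R^2)}$ and $ds\le\pi(1+s^2)\,dm(s)$, we have
\begin{equation}\label{Qbound}
Q(s)\,ds\le(1+s^2)\log\frac{3R}{\sqrt{1+s^2}}\;dm(s).
\end{equation}

\begin{lemma}\label{oneD}
Let $D>0$ and let $k$ be a positive continuous function on $[-R,R]$ with $\int k\,dm\le1$ and $\int\log k\,dm\ge-D$. Put $\ep=\int t^2k\,dm$. Then
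\begin{equation}\label{oneDeq}
1+1/\ep\le e^{D+2/R},\qquad\int kQ\,ds\le\Gamma\ep,
\end{equation}
where $\Gamma=e^{D+2/R}\log3R$. If $D\le3/N$, one can take $\Gamma=\log N+C$ with an absolute constant $C$.
\end{lemma}

\begin{proof}
By Jensen's inequality,
\[
-D+\int\log(1+t^2/\ep^2)\,dm\le\log\int k\,(1+t^2/\ep^2)\,dm\le\log(1+1/\ep).
\]
By Lemma \ref{BW} with $z=-i\ep$, the integral on the left is at least $2\log(1+1/\ep)-2/R$. This proves the first inequality in (\ref{oneDeq}). The second follows, since $\int kQ\,ds\le(1+\ep)\log3R$ by (\ref{Qbound}).

Now let $D\le3/N$, so that $\ep\ge cN$ with an absolute $c>0$. Put $\chi(s)=(1+s^2)\log_+(N/\sqrt{1+s^2})$. Then $\chi\le N^2$ and $\int\chi\,dm\le CN$. We have $k\le2(k-1-\log k)+2\log2$, where $k-1-\log k$ is nonnegative and has integral at most $D$. Hence $\int k\chi\,dm\le CN$, and (\ref{Qbound}) gives
\[
\int kQ\,ds\le(1+\ep)\log3N+\int k\chi\,dm\le(\log N+C)\,\ep .\qedhere
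\]
\end{proof}

\subsection{The estimate}

For a convex body $K\subset\R^{n+1}$ we denote by $S_K$ its surface area measure and by $h_K$ its support function, extended to $\R^{n+1}$ with homogeneity one. We use two classical facts. First, a smooth positive function on $\Sn$ with barycenter at the origin is the density of $S_K$ for a body with smooth support function and positive principal radii \cite{CY,Pog2}. Second, if $S_{K_j}\to S_K$ weakly, then $K_j\to K$ after suitable translations \cite[sections 8.2 and 8.5]{Sch}.

\begin{theorem}\label{holder}
Suppose $S_K=fg\,\sigma$, where $0\le f\in C^N(\Sn)$ and $g$ is a Borel function lying between two positive constants. Suppose that $g(x)\le\Lambda g(x')$ whenever $|x-x'|\le\delta$, where $\delta>0$ and $\Lambda\ge1$. Let $\Gamma$ be the number given by Lemma \ref{oneD} for $D=\log\Lambda+2/N$. Then $h_K\in C^{1,\alpha}(\Sn)$ with $\alpha=1/(\Gamma+2)$.
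\end{theorem}

\begin{proof}
Averaging over small rotations gives smooth functions $g_j\to g$ in $L^1$ which satisfy the same hypotheses as $g$. Choose smooth positive $f_j\to f$ in $C^N$. The matrix $\int x\otimes x\,dS_K$ is positive definite. Hence, after multiplying $f_j$ by $1+\la a_j,x\ra$ with suitable $a_j\to0$, the barycenter of $f_jg_j\sigma$ is at the origin. By the facts just recalled, it suffices to prove an a priori estimate for smooth $h=h_K$ with positive principal radii. In this proof $c$ and $C$ denote positive constants depending only on $n,\Lambda,\delta,\sup g,\|f\|_{C^N}$ and the diameter of $K$.

Put $\delta_0=\min(\delta,1)/(4R)$ and
\[
\Phi(x,v)=\int\big(h(x+tv)-h(x)\big)\,dm(t),\qquad
M=\sup_{0<|v|\le\delta_0|x|}\frac{|x|^\alpha\,\Phi(x,v)}{|v|^{1+\alpha}} .
\]
By convexity, $h(x+v)+h(x-v)-2h(x)\le C\Phi(x,v)$. Therefore a bound $M\le C$ implies a bound for $h$ in $C^{1,\alpha}(\Sn)$. The quotient defining $M$ is invariant under simultaneous dilation of $x$ and $v$, and it tends to zero as $v\to0$. So $M$ is attained at a pair $(x,v)$ with $|x|=1$. If $|v|=\delta_0$ then $M\le C$, and we may assume that $|v|<\delta_0$. Write $\Phi=\Phi(x,v)>0$, $e=v/|v|$ and $U(t)=h(x+tv)$.

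We vary the pair $(x,v)$ in three ways. First, dilating $v$ gives
\begin{equation}\label{dil}
\int tU'\,dm=(1+\alpha)\Phi,\qquad\int t^2U''\,dm\le\alpha(1+\alpha)\Phi .
\end{equation}
Thus the nonnegative function $B(t)=tU'(t)-U(t)+U(0)$ has integral $\alpha\Phi$. Second, moving $v$ in the direction $x$ and using Euler's relation $\la x,Dh(x+tv)\ra=U-tU'$, we get
\[
(1+\alpha)\Phi\,\frac{\la x,v\ra}{|v|^2}=-\int tB\,dm .
\]
Hence $|\la x,e\ra|\le R|v|\le1/4$. Third, moving $x$ gives
\[
\int D^2h(x+tv)\,dm-D^2h(x)\le\alpha\Phi\,\big((\alpha+2)\,x\otimes x-I\big).
\]
Let $V$ be the hyperplane spanned by $e$ and the vectors orthogonal to both $x$ and $e$. Let $A_t$ be the restriction of the form $D^2h(x+tv)$ to $V$. It is positive definite because $x+tv\notin V$. For $w\in V$ we have $|\la x,w\ra|\le|w|/4$, and so
\begin{equation}\label{matrix}
A_0\ge\int A_t\,dm+\tfrac12\alpha\Phi I\quad\mbox{on }V .
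\end{equation}
In particular, the function $k=U''/U''(0)$ satisfies $\int k\,dm\le1$. By (\ref{kernel}) and (\ref{Qbound}) it follows that $\Phi\le CU''(0)$.

Put $q=1/(n-1)$ and $S(A)=(\det A/A(e,e))^q$ for positive definite forms $A$ on $V$. The quotient $\det A/A(e,e)$ is the determinant of the Schur complement $w\mapsto\min_\tau A(w+\tau e,w+\tau e)$, a form on the $(n-1)$-dimensional space $V\cap e^\perp$. The Schur complement is monotone and superadditive in $A$. By Minkowski's determinant inequality, so is $S$. Thus (\ref{matrix}) gives
\begin{equation}\label{schur}
S(A_0)\ge\int S(A_t)\,dm+\tfrac12\alpha\Phi .
\end{equation}
Let $y_t=x+tv$. The kernel of $D^2h(y_t)$ is spanned by $y_t$, and the product of its other eigenvalues is $|y_t|^{-n}(fg)(y_t/|y_t|)$. Therefore
\[
\det A_t=(1-\la x,e\ra^2)\,g(y_t/|y_t|)\,\varphi(t),\qquad\varphi(t)=|y_t|^{-n-2}f(y_t/|y_t|).
\]
Put $\psi=\varphi/\varphi(0)$. The two terms on the right of (\ref{schur}) yield, respectively,
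\begin{equation}\label{two}
\int(\psi/k)^q\,dm\le\Lambda^q,\qquad
\varphi(0)\ge c\,\Phi^n|v|^{-2}=cM^n|v|^{n(1+\alpha)-2}\ge cM^n|v|^N .
\end{equation}
Let $p$ be the Taylor polynomial of $\psi$ at $0$ of degree $N-1$. Since $|\varphi^{(N)}|\le C|v|^N$, the second inequality in (\ref{two}) shows that $|\psi-p|\le\eta^2$ on $[-R,R]$, where $\eta=CM^{-n/2}$. It remains to bound $\eta$ from below, and we may assume that it is small.

Put $\tilde k=(1-\eta)k+\eta$. Since $|p|^q\le\psi^q+\eta^{2q}$, the first inequality in (\ref{two}) gives
\[
\int(|p|/\tilde k)^q\,dm\le\Lambda^q(1-\eta)^{-q}+\eta^q .
\]
By Jensen's inequality and Lemma \ref{BW}, it follows that $\int\log\tilde k\,dm\ge-\log\Lambda-2/N$ if $\eta\le c$. So Lemma \ref{oneD} applies to $\tilde k$, and $\ep=\int t^2\tilde k\,dm\ge c$. From (\ref{dil}), (\ref{kernel}) and (\ref{oneDeq}) we obtain
\[
\ep\le\alpha(1+\alpha)\int\tilde kQ\,ds+\eta R^2\le\alpha(1+\alpha)\Gamma\ep+\eta R^2 .
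\]
As $\alpha(1+\alpha)\Gamma<1$, this implies $\eta\ge c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part {\em (i)}]
For the Minkowski problem, apply Theorem \ref{holder} with $g=1$ and $\Lambda=1$.

For Aleksandrov's problem, let $K$ be the polar of the body bounded by $F$, so that $h=h_K=1/\rho$. The Gauss image of $\omega$ is the radial projection of the set $\tau(\omega)$ of points of $\partial K$ having an outward normal in $\omega$. Hence, with $dA$ the area element and $\nu_K$ the outward normal,
\begin{equation}\label{polar}
\mu(\omega)=\int_{\tau(\omega)}\frac{\la y,\nu_K(y)\ra}{|y|^{n+1}}\,dA(y),\qquad S_K(\omega)=\int_{\tau(\omega)}dA .
\end{equation}
Thus $S_K=fg\,\sigma$ with $g$ between two positive constants. Theorem \ref{holder} with $\Lambda=\sup g/\inf g$ shows that $h\in C^1$. Then (\ref{polar}) allows us to take $g=|Dh|^{n+1}/h$, which is continuous. Now apply Theorem \ref{holder} again, with $\Lambda=e^{1/N}$ and $\delta$ small. This time $D=3/N$ and $\Gamma=\log N+C$.
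\end{proof}

\section{Homogeneous solutions of the Monge-Amp\`ere equation}\label{hom}

Write points of $\R^n$ as $z=(x,x')\in\R\times\R^{n-1}$, and put $r=|x'|$, $s=r^2$. Fix $\alpha\in(0,1/2]$, an integer $\ell\ge1/\alpha$ and an even integer $d$ with $2\le d<n-2$. Put
\[
\gamma=1+\alpha,\quad b=\gamma-\frac1\ell,\quad\theta=(n-1)b+\alpha,\quad\beta=\frac{b-\alpha}\theta,\quad\nu=\frac{d+1-\alpha}{n-1}.
\]
Then $0<\nu<1\le b$, $0<\beta\theta<1$ and $\theta-d-1=(n-1)(b-\nu)>0$.

We look for solutions of the form
\begin{equation}\label{ansatz}
u_0=r^{\ell\gamma}G(t),\qquad t=x/r^\ell,
\end{equation}
with $G$ even. Let $Y=G'$ and $W=\gamma G-tY$. Differentiation gives
\begin{gather}
\partial_ru_0=\ell r^{\ell\gamma-1}W,\qquad\partial_x^2u_0=r^{\ell(\gamma-2)}Y',\label{first}\\
\det D^2u_0=\ell^nr^{\ell(n\gamma-2)-2(n-1)}\,W^{n-2}(bWY'-\alpha YW').\label{det}
\end{gather}

\subsection{A shooting argument}

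Let $\cP$ be the convex set of even polynomials $P\ge0$ of degree at most $d$ with $P(0)>0$. For $P\in\cP$ consider the problem
\begin{equation}\label{ode}
W^{n-2}(bWY'-\alpha YW')=P,\quad W'=\alpha Y-tY',\quad W(0)=1,\quad Y(0)=0 .
\end{equation}
With $\xi=\alpha tY/W$, the equations take the form
\begin{equation}\label{solved}
(b+\xi)Y'=PW^{1-n}+\alpha^2Y^2/W,\qquad(b+\xi)W'=\alpha bY-tPW^{1-n}.
\end{equation}
Let $[0,t_P)$ be the maximal interval on which the solution exists and $W>0$. There $Y'>0$. The function $G=1/\gamma+\int_0^tY$ satisfies $\gamma G-tY=W$. Hence $t^{-\gamma}G$ decreases, and $Y<\gamma G/t$ stays bounded on bounded intervals. It follows that if $t_P<\infty$, then $Y$ has a finite limit and $W\to0$ as $t\to t_P$.

Introduce the functions
\[
\Theta=\frac{\theta\xi}{b+\xi},\quad J=\int_0^t\frac{\Theta(\tau)}{\tau}\,d\tau,\quad E=e^{-J},\quad M=\alpha bW^{n-1}Y,\quad I=ME .
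\]
Substitution of (\ref{solved}) gives
\begin{align}
M'&=\Theta M/t+(\alpha-\Theta)P,\quad\mbox{that is,}\quad I'=(\alpha-\Theta)PE,\label{I}\\
\xi'/\xi&=(1-\beta\Theta)/t+(\alpha+\beta\Theta)P/M .\label{xi}
\end{align}
By (\ref{xi}), $t\xi'/\xi\ge1/\ell$. Thus $\xi$ increases to infinity and $\Theta$ increases to $\theta$ as $t\to t_P$, whether $t_P$ is finite or not. If $t_P<\infty$, then $M\to0$ and $I\to0$. If $t_P=\infty$, then $E=O(t^{-\theta'})$ for every $\theta'<\theta$, and so $I$ has a limit $I(\infty)\ge0$.

We say that $P$ is {\em of type $-$} if $t_P<\infty$, {\em of type $+$} if $t_P=\infty$ and $I(\infty)>0$, and {\em critical} if $t_P=\infty$ and $I(\infty)=0$.

\begin{proposition}\label{shoot}
If $\cP$ contains a polynomial of type $+$, then it contains a critical polynomial which is positive on $\R$ and has degree exactly $d$.
\end{proposition}

\begin{proof}
We show first that both types are open conditions in $\cP$. Let $P$ be of type $+$ and fix $\theta'\in(d+1,\theta)$. For large $t_1$,
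\[
\Theta(t_1)>\theta',\qquad I(t_1)>\theta E(t_1)\int_{t_1}^\infty P(t)(t/t_1)^{-\theta'}dt,
\]
since the last expression is $O(E(t_1)t_1^{d+1})$ and tends to zero. These inequalities persist under small changes of $P$. By (\ref{I}) and the monotonicity of $\Theta$, they keep $I$ above a positive constant for $t\ge t_1$. So they imply type $+$.

Let $P$ be of type $-$ and put $t_2=t_P+1$. For $t_1$ close to $t_P$,
\[
\Theta(t_1)>\alpha+1,\qquad M(t_1)<\int_{t_1}^{t_2}P(t)(t/t_1)^{-\theta}dt .
\]
These inequalities also persist. If the perturbed solution existed on $[0,t_2]$, then (\ref{I}) would give $I(t_2)<0$, which is impossible.

Next, (\ref{I}) can be integrated in the form
\[
I=tPE-\int_0^t\big((1-\alpha)P+\tau P'\big)E\,d\tau .
\]
If $t_P=\infty$, then $tPE\to0$. For $P=1+t^d$ this would give $I(\infty)<0$, so $1+t^d$ is of type $-$. The segment joining it to a polynomial of type $+$ is connected, and therefore contains a critical polynomial in its interior.
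\end{proof}

\subsection{Regularity on the axis}

We need an elementary fact about equations with a regular singular point. Let $a$ and $g$ be continuous on $[0,\zeta_0]$, with $a(0)>0$ and $a-a(0)=O(\zeta^{1/2})$. The only bounded solution of $\zeta\omega'+a\omega=g$ is
\begin{equation}\label{fuchs}
\omega(\zeta)=e^{-A(\zeta)}\int_0^1\tau^{a(0)-1}e^{A(\tau\zeta)}g(\tau\zeta)\,d\tau,\qquad A(\zeta)=\int_0^\zeta\frac{a(\tau)-a(0)}\tau\,d\tau .
\end{equation}
If $g-g(0)=O(\zeta^{1/2})$, then $\omega-\omega(0)=O(\zeta^{1/2})$. If $a,g\in C^j$ with $j\ge1$, then $\omega\in C^j$.

Let $\Pi=\{(x,s):s\ge0\}\setminus\{(0,0)\}$. Smoothness on $\Pi$ is understood up to the boundary.

\begin{theorem}\label{model}
Suppose that $\kappa=\ell(\gamma-\nu)/2$ is an integer, and let $P$ be critical, positive and of degree $d$. Then the function $u_0$ defined by {\em (\ref{ansatz})} and {\em (\ref{ode})} extends to a convex function on $\R^n$. The functions $u_0$, $\partial_x^2u_0$ and $s^{1-\kappa}\partial_su_0$ are smooth and positive on $\Pi$, and $u_0(x,0)=c|x|^{1+\alpha}$ with $c>0$. Moreover,
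\begin{equation}\label{poly}
\det D^2u_0=s^{(n-1)(\kappa-1)}f_0,\qquad f_0=\ell^nr^{\ell d}P(x/r^\ell),
\end{equation}
and $f_0$ is a polynomial in $x$ and $s$ which is positive on $\Pi$.
\end{theorem}

\begin{proof}
The problem (\ref{ode}) is invariant under $(t,Y)\mapsto(-t,-Y)$, so $G$ extends to a smooth even function. Formula (\ref{poly}) follows from (\ref{det}), because $n\gamma-2-d=(n-1)(\gamma-\nu)$. By (\ref{first}) and (\ref{poly}), $D^2u_0$ is positive definite for $r>0$. Convexity will follow by continuity once we have examined $u_0$ near $r=0$, that is, for $t\to\infty$.

Regard $X=1/\xi$, $\bar M=M/t^{d+1}$ and $\bar P=P/t^d$ as functions of $\zeta=t^{-2/\ell}=s|x|^{-2/\ell}$. Then $\bar P$ is a polynomial with $\bar P(0)>0$, and $\Theta=\theta/(1+bX)$. Equations (\ref{I}) and (\ref{xi}) become
\begin{gather}
\zeta\bar M'+\tfrac\ell2(\Theta-d-1)\bar M=\tfrac\ell2(\Theta-\alpha)\bar P,\label{Mbar}\\
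\zeta X'=\Xi X,\qquad\Xi=\tfrac\ell2\big(1-\beta\Theta+(\alpha+\beta\Theta)\bar P/\bar M\big).\label{X}
\end{gather}
Since $P$ is critical, $M(t)=E(t)^{-1}\int_t^\infty(\Theta-\alpha)PE\,d\tau$. After scaling $\tau$ by $t$, dominated convergence shows that $\bar M\to b\bar P(0)/(b-\nu)$ as $\zeta\to0$. Hence $\Xi\to\kappa\ge1$, and $X=O(\zeta^{1/2})$. Applying (\ref{fuchs}) to (\ref{Mbar}), we get $\Xi-\kappa=O(\zeta^{1/2})$. Therefore $X=\zeta^\kappa\phi$, where $\phi$ is continuous and positive and $\zeta\phi'=(\Xi-\kappa)\phi$. In particular, $X'=\zeta^{\kappa-1}\phi\,\Xi$ is continuous.

If $X\in C^j$ with $j\ge1$, then $\bar M$ and $\Xi$ are in $C^j$ by (\ref{fuchs}). Then $\phi\in C^j$, and so $X\in C^{j+1}$. Thus $\bar M$ and $\phi$ are smooth up to $\zeta=0$. From $W^n=tM/(b\xi)$ and $Y=\xi W/(\alpha t)$ we obtain $W=t^\nu B_1(\zeta)$ and $Y=t^\alpha B_2(\zeta)$ with $B_1,B_2$ smooth and positive. Consequently,
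\[
u_0=\gamma^{-1}|x|^\gamma(\zeta^\kappa B_1+B_2),\qquad s^{1-\kappa}\partial_su_0=\tfrac\ell2|x|^\nu B_1 ,
\]
and the remaining assertions follow.
\end{proof}

\section{Construction of a polynomial of type $+$}\label{pol}

From now on $N=\lfloor n/60\rfloor$, $L=\log N$ and $d=4N$.

\begin{theorem}\label{plus}
There is an absolute constant $C_0$ such that, for all large $n$, for $1/\alpha=\lfloor L-C_0\rfloor$ and for every integer $\ell\ge1/\alpha$, the set $\cP$ contains a polynomial of type $+$.
\end{theorem}

In this section $c$, $C$ and the constants in $O(\cdot)$ are absolute and do not depend on $C_0$. We take $n$ so large that, in particular, $\alpha\le2/L$ and
\[
y_*:=2\pi(1+1/L)\le7 .
\]

\subsection{The polynomial}

For an integer $k\geq1$ define the even polynomials
\[
B_k(u)=\frac12\prod_{j=1}^k\Big(1+\frac uj\Big)+\frac12\prod_{j=1}^k\Big(1-\frac uj\Big),\qquad
p_k(x)=\frac{B_k(\sqrt{1-x^2})^2}{B_k(1)^2}.
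\]
The substitution $u=\sqrt{1-x^2}$ is the classical device, familiar from Chebyshev polynomials, for producing a high peak on $[-1,1]$. Put
\[
a(x)=1-\sqrt{(1-x^2)_+},\qquad g_k(x)=\sum_{j=1}^k\log(1+x^2/j^2).
\]
We claim that
\begin{align}
\log p_k(x)&\le-2(\log k-C)\,a(x)+g_k(x){\bf 1}_{x>1}&&(x\ge0),\label{pk1}\\
(\log p_k)'(x)&=-2(\log k+O(1))\,a'(x)&&(0\le x\le3/4),\label{pk2}\\
g_k'(x)&\le2\arctan(k/x)\le\pi/(1+x/(4k))&&(x>0).\label{gk}
\end{align}
Indeed, for $0\le u\le1$ write $B_k=\frac12(1+\vartheta)\prod(1+u/j)$, where $\vartheta=\prod(j-u)/(j+u)$. Then $0\le\vartheta\le1-u$, and the logarithmic derivative of $\prod(1+u/j)$ is $\log k+O(1)$. This gives (\ref{pk1}) for $x\le1$. For $u\ge1/2$, the product of the factors of $\vartheta$ with $j\ge2$ is $O(1/k)$ and has logarithmic derivative $O(\log k)$. So $\vartheta'=O(1)$, which gives (\ref{pk2}). For $x>1$ the number $u$ is imaginary, $B_k(u)^2\le e^{g_k(x)}$ and $B_k(1)=(k+1)/2$. This completes (\ref{pk1}). Finally, (\ref{gk}) follows by comparing the sum with an integral.

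Let $T=2^{j_0}$ be the power of $2$ with $L/400<T\le L/200$. Put $N_j=\lfloor2^{-j}N\rfloor$ and
\[
p(t)=\prod_{j=0}^{j_0}p_{N_j}(2^{-j}t),\qquad A(t)=2\sum_{j=0}^{j_0}(L-j-C_1)\,a(2^{-j}t).
\]
Then $p\in\cP$ and $p(0)=1$. For a suitable absolute constant $C_1$, (\ref{pk1})--(\ref{gk}) give
\begin{equation}\label{pA}
\log p\le-A+2\pi t\,{\bf 1}_{t>1}\quad(t\ge0),\qquad(\log p)'=-A'+O(t)\quad(0\le t\le3/4).
\end{equation}
Since $\int_0^1a'(x)\,dx/x=\pi/2$, we also have
\begin{equation}\label{intA}
\int_0^T\frac{A'}t\,dt=2\pi L+O(1),\qquad\int_{1/2}^T\frac{A'\log2t}t\,dt\le CL .
\end{equation}
Define a weight $\omega$ and a function $V$ by
\[
\omega(t)=\exp\Big(-\int_T^{\max(t,T)}\frac{y_*\,d\tau}{1+\tau/(4N)}\Big),\qquad V(t)=\int_t^\infty\tau p\,\omega\,d\tau .
\]

\begin{lemma}\label{tail}
We have
\begin{align}
V(t)&\le CL^{-1}(1+t^2)^2e^{y_*t-A(t)}&&(0\le t\le T),\label{V1}\\
p(t)/V(t)&\ge A'(t)/t-C&&(0<t\le1/2).\label{V2}
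\end{align}
\end{lemma}

\begin{proof}
Put $\Omega=A-y_*(t-1)_+$, so that $p\le Ce^{-\Omega}$. For $0<t<T$, the term of $A$ with the least $j$ such that $2^j>t$ shows that $A'\ge Lt/(4(1+t^2))$ almost everywhere. For $1\le t<T$ this is at least $25$. Hence $\Omega'\ge Lt/(8(1+t^2))$ on $(0,T)$, that is,
\begin{equation}\label{decay}
e^{-\Omega(\tau)}\le e^{-\Omega(t)}\Big(\frac{1+t^2}{1+\tau^2}\Big)^{L/16},\qquad0\le t\le\tau\le T .
\end{equation}
It follows that $\int_t^T\tau p\,d\tau\le CL^{-1}(1+t^2)e^{-\Omega(t)}$.

For $\tau\ge T$ we have $\log p\le-A(T)+\sum_jg_{N_j}(2^{-j}\tau)$. By (\ref{gk}), this sum is at most $2\pi T$ at $\tau=T$, and its derivative is at most $2\pi/(1+\tau/(4N))$. Since $y_*-2\pi=2\pi/L$, we obtain
\[
V(T)\le Ce^{-\Omega(T)}\int_T^\infty\tau\Big(\frac{4N+\tau}{4N+T}\Big)^{-8\pi N/L}d\tau\le CL^2e^{-\Omega(T)} .
\]
By (\ref{decay}) and $T>L/400$, this is at most $CL^{-2}(1+t^2)^2e^{-\Omega(t)}$ for every $t\in[0,T]$. This proves (\ref{V1}).

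On $(0,3/4]$ the function $A'(t)/t$ increases and lies between $cL$ and $CL$. For $t\le1/2$, the second relation in (\ref{pA}) therefore gives
\[
\int_t^{3/4}\tau p\,d\tau\le p(t)\int_t^\infty\tau e^{-(A'(t)/t-C)(\tau^2-t^2)/2}d\tau=\frac{p(t)}{A'(t)/t-C}.
\]
Also $V(3/4)\le Ce^{-cL}p(t)$, by (\ref{V1}) and (\ref{pA}). These two bounds imply (\ref{V2}).
\end{proof}

\subsection{Proof of Theorem \ref{plus}}

We show that $P=\lambda p$ is of type $+$ for a suitable $\lambda>0$. For the solution of (\ref{ode}) put
\[
y=\frac{\theta\xi e^{\beta J}}{bt},\qquad H=\frac Iy .
\]
Then $y(0)=0$ and $H(0)=b^2/\theta$. By (\ref{I}) and (\ref{xi}),
\begin{equation}\label{yH}
y'=(\alpha+\beta\Theta)\frac{PE}H,\qquad H'=-(1+\beta)\frac{J'}y\,tPE,\qquad J'=\frac y{e^{\beta J}+ty/\theta}.
\end{equation}
In particular, $y$ increases. Also $(e^{\beta J})'\le\beta y$, so that $e^{\beta J}\le1+ty/\theta$ and
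\begin{equation}\label{Jy}
\frac y{1+2ty/\theta}\le J'\le y .
\end{equation}

We choose $\lambda$ so that $t_P>T$ and $y(T)=y_*$. To see that this is possible, consider the set of $\lambda$ for which $t_P>T$ and $y(T)<y_*$. It is open and contains all small $\lambda$. It is bounded, because on it $y(T)\ge\alpha\lambda e^{-y_*T}H(0)^{-1}\int_0^Tp\,dt$. Take its supremum. For this $\lambda$, continuous dependence shows that $y\le y_*$ on $[0,T]\cap[0,t_P)$. Since $y\to\infty$ at a finite $t_P$, we have $t_P>T$, and then $y(T)=y_*$ by openness.

For $t\ge T$, (\ref{Jy}) and the inequality $\theta\ge56N$ give $J'\ge y_*/(1+t/(4N))$. Hence $E\le E(T)\omega$ there. If
\begin{equation}\label{goal}
H(T)>(1+\beta)\lambda E(T)V(T),
\end{equation}
then by (\ref{yH}) the function $H$ stays above a positive constant for $t\ge T$. So does $I=yH$, and $P$ is of type $+$.

Suppose that (\ref{goal}) fails. We shall deduce that $1/\alpha\ge L-C$, which is false if $C_0$ is large. Since $E$ decreases and $-H'\le(1+\beta)tPE$, we have
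\begin{equation}\label{HV}
H(t)\le(1+\beta)\lambda E(t)V(t),\qquad0\le t\le T .
\end{equation}
Put $\alpha'=\alpha/(1+\beta)$. By (\ref{yH}), (\ref{HV}) and (\ref{V2}),
\begin{equation}\label{half}
y(1/2)\ge\alpha'\int_0^{1/2}\frac pV\,dt\ge\alpha'\Big(\int_0^{1/2}\frac{A'}t\,dt-C\Big).
\end{equation}

On $[1/2,T]$ we use the function $Z=y_*t-\log\big(LH/(\lambda E)\big)$. By (\ref{HV}) and (\ref{V1}),
\[
Z\ge A-C-2\log(1+t^2).
\]
On the other hand, on $[1/2,1/2+1/L]$ we have $-H'\ge c\lambda e^{-A(1/2)}$ by (\ref{yH}), (\ref{Jy}) and (\ref{pA}). Since $H>0$, this gives $H(1/2)\ge c\lambda L^{-1}e^{-A(1/2)}$, and so $Z(1/2)\le A(1/2)+C$. Integration by parts now yields
\begin{equation}\label{parts}
\int_{1/2}^Tt^{-1-\alpha'}(Z-A)'\,dt\ge-C .
\end{equation}
By (\ref{yH}) we have $ty'\ge-\alpha'H'/H=\alpha'(Z'+J'-y_*)$. By (\ref{Jy}) we have $J'\ge y-CL/n$ on $[0,T]$. Therefore
\[
\big(t^{-\alpha'}(y-y_*)\big)'\ge\alpha't^{-1-\alpha'}(Z'-CL/n).
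\]
Integrate over $[1/2,T]$ and use $y(T)=y_*$, (\ref{half}) and (\ref{parts}). The result is
\[
y_*\ge\alpha'\Big(\int_0^{1/2}\frac{A'}t\,dt+\int_{1/2}^T(2t)^{-\alpha'}\frac{A'}t\,dt-C\Big).
\]
Since $(2t)^{-\alpha'}\ge1-\alpha'\log2t$ and $\alpha'L\le2$, it follows from (\ref{intA}) that
\[
2\pi(1+1/L)\ge\alpha'(2\pi L-C).
\]
As $\beta\le1/(n-1)$, this gives $1/\alpha\ge L-C$. \qed

\section{Closed hypersurfaces with a singular point}\label{closed}

Let $n$ and $\alpha$ be as in Theorem \ref{plus}. Choose $\ell$ so that $\ell\alpha$ and $\kappa=\ell(\gamma-\nu)/2$ are integers; then $1\le\kappa<\ell$. Theorem \ref{plus}, Proposition \ref{shoot} and Theorem \ref{model} provide a function $u_0$. We must correct $u_0$ to account for the lower order terms in (\ref{MA}).

\subsection{Correction of the homogeneous solution}

For a function $u(x,s)$ put $w=\cD u$, where $\cD=s^{1-\kappa}\partial_s$. Then
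\[
\det D^2u=s^{(n-1)(\kappa-1)}\cM(u),\qquad
\cM(u)=2^{n-1}w^{n-2}\big[u_{xx}((2\kappa-1)w+2sw_s)-2s^\kappa w_x^2\big],
\]
and $\cM(u_0)=f_0>0$ on $\Pi$. Let $\cL$ be the linearization of $\log\cM$ at $u_0$. For $s>0$ it is the elliptic operator $\cL\phi=\operatorname{tr}((D^2u_0)^{-1}D^2\phi)$. For $s=0$,
\begin{equation}\label{axis}
\cL\phi=\frac{\phi_{xx}}{\partial_x^2u_0}+(n-1)\frac{\cD\phi}{\cD u_0}.
\end{equation}

We say that $\phi$ has degree $\lambda$ if $\phi(\tau x,\tau^{2/\ell}s)=\tau^\lambda\phi(x,s)$ for all $\tau>0$. The function $\varrho=(x^2+s^\ell)^{1/2}$ has degree one, and $\cD\varrho$ is smooth on $\Pi$. Let $\cE_\lambda$ be the space of finite sums $\sum(\log\varrho)^j\phi_j$, where the $\phi_j$ are smooth on $\Pi$, even in $x$ and of degree $\lambda$. Let $\cU_\lambda$ be the subspace in which each $\cD\phi_j$ is also smooth on $\Pi$. Thus $u_0\in\cU_\gamma$.

\begin{lemma}\label{onto}
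For every real $\lambda_0$, the map $\cL:\cU_{\lambda_0}\to\cE_{\lambda_0-\gamma}$ is onto.
\end{lemma}

\begin{proof}
Let $e\in\cE_0$ be free of logarithms. For complex $\lambda$ we look for a solution of degree $\lambda$ of $\cL\phi=\varrho^{\lambda-\gamma}e$. For $x>0$ write $\phi=x^\lambda\psi(\zeta)$ with $\zeta=sx^{-2/\ell}$. Near $\zeta=0$ the equation is equivalent to a system
\[
\psi'=\zeta^{\kappa-1}\omega,\qquad\zeta\omega'+a_1\omega=a_2\psi+a_3 ,
\]
whose coefficients are smooth in $\zeta$ and entire in $\lambda$. The formula for $\cM$ shows that $a_1(0)=(n-1)(2\kappa-1)/2>0$. By (\ref{fuchs}) the system becomes a linear Volterra equation for $\psi$. Successive approximations give, for each prescribed value of $\psi(0)$, a solution which is entire in $\lambda$. It is smooth in $\zeta$ by (\ref{fuchs}) and induction.

For $s>0$ the equation is a regular linear ordinary differential equation in $t=x/r^\ell$, invariant under $t\mapsto-t$. So the solution continues to $x=0$, and its even extension is a smooth solution precisely when $\phi_x(0,1)=0$. Let $\phi^1_\lambda$ be the solution with $\psi(0)=0$, and let $\phi^0_\lambda$ be the solution of the homogeneous equation with $\psi(0)=1$. Put $\Delta(\lambda)=\partial_x\phi^0_\lambda(0,1)$.

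We claim that $\Delta(i)\ne0$. Otherwise $\phi=\phi^0_i$ is a nonzero solution on $\Pi$ of degree $i$. Then $|\phi|^2$ has degree zero and attains a positive maximum. At a maximum point $\cL|\phi|^2\le0$; if the point lies on the axis, this follows from (\ref{axis}). But $\cL\phi=0$, and the derivative of $\phi$ along the dilations is $i\phi\ne0$. On the axis this derivative is $x\phi_x$. In both cases we get $\cL|\phi|^2>0$, a contradiction.

Hence $\phi_\lambda=\phi^1_\lambda-\Delta(\lambda)^{-1}\partial_x\phi^1_\lambda(0,1)\,\phi^0_\lambda$ is a meromorphic family of smooth even solutions, with $\cD\phi_\lambda$ smooth. The real part of the residue of $j!\,(\lambda-\lambda_0)^{-j-1}\phi_\lambda$ at $\lambda_0$ belongs to $\cU_{\lambda_0}$, and $\cL$ maps it to $\varrho^{\lambda_0-\gamma}(\log\varrho)^je$.
\end{proof}

\begin{proposition}\label{correct}
Let $\Psi$ be a smooth function near the origin of $\R^3$ with $\Psi(0)=1$. There is a convex $C^1$ function $u$ near the origin of $\R^n$, smooth for $z\ne0$, such that $u(x,0)=(c+o(1))|x|^{1+\alpha}$ with $c>0$, and
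\[
\Psi\big(u,|Du|^2,\la z,Du\ra\big)\det D^2u
\]
extends to a smooth function near the origin.
\end{proposition}

\begin{proof}
Consider $u=u_0+u_1+\dots+u_k$ with $u_j\in\cU_{\gamma+j/\ell}$. The functions
\[
u,\qquad|Du|^2=u_x^2+4s^{2\kappa-1}w^2,\qquad\la z,Du\ra=xu_x+2s^\kappa w
\]
are finite sums of elements of the spaces $\cE_{j/\ell}$ with $j\ge1$. By Taylor's formula, $\log(\Psi\cM(u)/f_0)$ has an asymptotic expansion $\sum_{j\ge1}e_j$ as $\varrho\to0$, with $e_j\in\cE_{j/\ell}$, and this expansion can be differentiated termwise. Adding a term $u_{k+1}$ leaves $e_1,\dots,e_k$ unchanged and adds $\cL u_{k+1}$ to $e_{k+1}$. By Lemma \ref{onto} we can choose the $u_j$ successively so that all $e_j$ vanish.

As in Borel's lemma, put $u=u_0+\sum_{j\ge1}\chi(\varrho/\ep_j)u_j$, where $\chi$ is a cutoff function equal to one near zero and $\ep_j\to0$ sufficiently fast. Then $u$ and $\cD u$ are smooth on $\Pi$ and have termwise differentiable expansions $\sum u_j$ and $\sum\cD u_j$. Hence $\Psi\cM(u)-f_0$ and all its derivatives vanish to infinite order at the origin. Since $f_0$ is a polynomial, $\Psi\det D^2u$ is smooth.

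Near the origin the ratios of $u$, $u_{xx}$, $\cD u$ and $\cM(u)$ to the corresponding quantities for $u_0$ tend to one, and $Du\to0$. So $D^2u$ is positive definite for $s>0$, the function $u$ is convex by continuity, and it has the stated behavior on the axis.
\end{proof}

\subsection{Proof of Theorem \ref{main}, part (ii)}

Apply Proposition \ref{correct} with
\[
\Psi(a_1,a_2,a_3)=(1+a_1)\big(a_2+(1+a_1-a_3)^2\big)^{-\frac{n+1}2},
\]
and suppose that $u$ is defined for $|z|\le\delta$. Let $h_1(z,z_{n+1})=(z_{n+1}^2/4+\Lambda^2|z|^2)^{1/2}$, where $\Lambda$ is so large that $h_1(z,1)>1+u(z)$ for $|z|=\delta$. Note that $h_1(0,1)<1+u(0)$. For $|z|\le\delta$ let $h(z,1)$ be a smooth convex regularization of the maximum of $1+u(z)$ and $h_1(z,1)$, equal to the former near $z=0$ and to the latter near $|z|=\delta$. Extend $h$ with homogeneity one to the cone over this ball, and put $h=h_1$ outside the cone.

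The function $h$ is convex on $\R^{n+1}$. Away from the origin it is positive and $C^1$, and it is smooth outside the ray through $(0,1)$. Thus it is the support function of a convex body $K$, and $F=\{h=1\}$ is a closed convex hypersurface with radial function $1/h$. Since $h$ is differentiable at $(0,1)$, the measure $S_K$ has no atom there. By (\ref{polar}), the integral Gauss curvature of $F$ has the density $f$ given by (\ref{MA}), which is smooth away from $(0,1)$. Near this point, in the coordinates $z\mapsto(z,1)/\sqrt{1+|z|^2}$,
\[
f=(1+|z|^2)^{\frac{n+1}2}\,\Psi\big(u,|Du|^2,\la z,Du\ra\big)\det D^2u .
\]
Hence $f\in C^\infty(\Sn)$. On the other hand, $h(x,0,1)=1+(c+o(1))|x|^{1+\alpha}$. So $\rho$ belongs to no class $C^{1,\alpha'}$ with $\alpha'>\alpha$, and $1/\alpha\ge\log n-C$ by Theorem \ref{plus}. Increasing $C$ gives the assertion.

For the Minkowski problem, repeat the construction with $u=u_0$. The density of $S_K$ near $(0,1)$ is then $(1+|z|^2)^{(n+2)/2}\det D^2u_0$, which is smooth by (\ref{poly}). \qed

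\begin{remark}
{\em The equation (\ref{MA}) entered the proofs only through the fact that the factor in front of the determinant is a smooth positive function of $h$ and $|\nabla h|^2$. Hence, for all real $p$ and $q$, Theorem \ref{main} holds with the same constants for positive solutions of the $L_p$ dual Minkowski problem \cite{LYZ},
\[
h^{1-p}(h^2+|\nabla h|^2)^{\frac{q-n-1}2}\det(\nabla^2h+hI)=f .
\]
For the examples one takes $\Psi=(1+a_1)^{1-p}(a_2+(1+a_1-a_3)^2)^{(q-n-1)/2}$.}
\end{remark}

\begin{remark}
{\em The restriction of $u_0$ to a ball centered at the origin solves a Dirichlet problem for the Monge-Amp\`ere equation with smooth boundary values and a nonnegative polynomial right hand side. Thus the bound $1/(\log n-C)$ on the H\"older exponent of the gradient applies to that problem as well.}
\end{remark}

\begin{thebibliography}{99}

\bibitem{Al} A.D. Aleksandrov, Existence and uniqueness of a convex surface with a given integral curvature, C. R. (Doklady) Acad. Sci. URSS 35 (1942), 131--134.

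\bibitem{Caf} L.A. Caffarelli, Some regularity properties of solutions of Monge Amp\`ere equation, Comm. Pure Appl. Math. 44 (1991), 965--969.

\bibitem{CHS} L. Caffarelli, R. Hardt and L. Simon, Minimal surfaces with isolated singularities, Manuscripta Math. 48 (1984), 1--18.

\bibitem{CY} S.-Y. Cheng and S.-T. Yau, On the regularity of the solution of the $n$-dimensional Minkowski problem, Comm. Pure Appl. Math. 29 (1976), 495--516.

\bibitem{DS} P. Daskalopoulos and O. Savin, On Monge-Amp\`ere equations with homogeneous right-hand sides, Comm. Pure Appl. Math. 62 (2009), 639--676.

\bibitem{DPZ} S. Dinew, S. Pli\'s and X. Zhang, Regularity of degenerate Hessian equations, arXiv:1805.05761.

\bibitem{FGR} G. Freud, A. Giroux and Q.I. Rahman, Sur l'approximation polynomiale avec poids $\exp(-|x|)$, Canad. J. Math. 30 (1978), 358--372.

\bibitem{Guan} P. Guan, $C^2$ a priori estimates for degenerate Monge-Amp\`ere equations, Duke Math. J. 86 (1997), 323--346.

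\bibitem{GL} P. Guan and Y.Y. Li, $C^{1,1}$ estimates for solutions to a problem of Alexandrov, Comm. Pure Appl. Math. 50 (1997), 789--811.

\bibitem{GTW} P. Guan, N.S. Trudinger and X.-J. Wang, On the Dirichlet problem for degenerate Monge-Amp\`ere equations, Acta Math. 182 (1999), 87--104.

\bibitem{IL} H. Ishii and P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, J. Differential Equations 83 (1990), 26--78.

\bibitem{Kor} N.J. Korevaar, Convex solutions to nonlinear elliptic and parabolic boundary value problems, Indiana Univ. Math. J. 32 (1983), 603--614.

\bibitem{LYZ} E. Lutwak, D. Yang and G. Zhang, $L_p$ dual curvature measures, Adv. Math. 329 (2018), 85--132.

\bibitem{Lyu} Y. Lyu, On the Dirichlet problem for the degenerate $k$-Hessian equation, arXiv:2511.09205.

\bibitem{Ol83} V. Oliker, Existence and uniqueness of convex hypersurfaces with prescribed Gaussian curvature in spaces of constant curvature, Sem. Inst. Mat. Appl. ``Giovanni Sansone'', Firenze, 1983.

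\bibitem{Ol07} V. Oliker, Embedding $\Sn$ into $\R^{n+1}$ with given integral Gauss curvature and optimal mass transport on $\Sn$, Adv. Math. 213 (2007), 600--620.

\bibitem{Pog1} A.V. Pogorelov, Extrinsic Geometry of Convex Surfaces, Amer. Math. Soc., Providence, 1973.

\bibitem{Pog2} A.V. Pogorelov, The Minkowski Multidimensional Problem, Winston, Washington, 1978.

\bibitem{Ran} T. Ransford, Potential Theory in the Complex Plane, Cambridge Univ. Press, 1995.

\bibitem{Sch} R. Schneider, Convex Bodies: The Brunn-Minkowski Theory, second edition, Cambridge Univ. Press, 2014.

\bibitem{Wang} X.-J. Wang, Some counterexamples to the regularity of Monge-Amp\`ere equations, Proc. Amer. Math. Soc. 123 (1995), 841--845.

\end{thebibliography}
\end{document}
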